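\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The pair correlation of quadratic sequences in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

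\begin{abstract}
Let $\al\in\R^d$. We show that the sequence $n^2\al$ has Poissonian pair correlation on the torus $\R^d/\Z^d$ whenever $\|\ba\cdot\al\|\gg|\ba|^{-\omega}$ for all non-zero $\ba\in\Z^d$ and some $\omega<2d$. The threshold $2d$ is best possible. The result applies to every algebraic $\al$ for which the sequence is equidistributed, for example to $(n^2\sqrt2,n^2\sqrt3)$. For $d\ge2$ the conclusion was known only for almost all $\al$. The proof uses the large sieve, the larger sieve and random sampling, and needs no automorphic forms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a vector $\al\in\R^d$ and a bounded set $B\subset\R^d$, put
\[
R_N(B):=\frac1N\#\left\{(m,n,\bb):\ \begin{array}{l}1\le m,n\le N,\ m\ne n,\ \bb\in\Z^d,\\ N^{1/d}\big((m^2-n^2)\al-\bb\big)\in B\end{array}\right\}.
\]
This counts the differences between the points $n^2\al$ of the torus $\R^d/\Z^d$ at the scale $N^{-1/d}$ of their mean spacing. The sequence has \emph{Poissonian pair correlation} if $R_N(B)\to\vol(B)$ for every box $B$, as happens for independent uniform random points. The same limit then holds for all Jordan measurable $B$, and so for balls in any norm. Our aim is to prove this for explicitly given $\al$.

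Most of the literature concerns $d=1$. Rudnick and Sarnak \cite{RS} proved that the pair correlation is Poissonian for almost all $\alpha$, and it was conjectured that a mild Diophantine condition suffices \cite{RS,RSZ,HB}. Marklof and Str\"ombergsson \cite{MS} related the conjecture to sparse sets of points on closed horocycles, and Truelsen \cite{Tru} related it to a divisor problem. Heath-Brown \cite{HB} used lattice point counting to show that $R_N([-s,s])=2s+O(s^{7/8})$ for $1\le s\le\log N$ when $\alpha$ is of type $9/4$. The conjecture was recently proved in \cite{PC} for all $\alpha$ of irrationality exponent less than $3$, by combining Hecke averages on congruence covers with a determinant estimate.

For $d\ge2$, it follows from work of Hinrichs, Kaltenb\"ock, Larcher, Stockinger and Ullrich \cite{HKLSU} that $R_N([-s,s]^d)\to(2s)^d$ for almost all $\al$. To our knowledge, this has not been proved for any specific $\al$, nor under any Diophantine condition. We say that $\al$ is of \emph{linear type} $\omega$ if
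\begin{equation}\label{dioph}
\|\ba\cdot\al\|\gg|\ba|^{-\omega}\qquad(\ba\in\Z^d\setminus\{0\}).
\end{equation}
Dirichlet's theorem forces $\omega\ge d$, and almost every $\al$ is of linear type $\omega$ for all $\omega>d$. We solve the problem in every dimension:

\begin{theorem}\label{main}
Let $d\ge1$, and let $\al\in\R^d$ be of linear type $\omega$ for some $\omega<2d$. For every $A\ge1$, uniformly for $N\ge2$ and for boxes $B\subset[-A,A]^d$, we have
\[
R_N(B)=\vol(B)+O_{\al,A}\left((\log N)^{-1/(22(d+1))}\right).
\]
\end{theorem}

By Schmidt's theorem \cite{Sch}, the hypothesis holds if the $\alpha_i$ are algebraic and $1,\alpha_1,\dots,\alpha_d$ are linearly independent over $\mathbb Q$. For $\al=(\sqrt2,\sqrt3)$, taking norms already gives \eqref{dioph} with $\omega=3<4$. When $d=1$, the limit in Theorem \ref{main} is the result of \cite{PC}, of which we obtain a different proof.

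The number $2d$ cannot be increased. For $d=1$ the obstruction was noted in \cite{RS,HB}.

\begin{theorem}\label{sharp}
If $\inf_{\ba\ne0}|\ba|^{2d}\|\ba\cdot\al\|=0$, then $\limsup_{N\to\infty}R_N([-1,1]^d)=\infty$.
\end{theorem}

Thus the only vectors left undecided are some of those for which the infimum of the admissible $\omega$ is exactly $2d$. We prove nothing about correlations of higher order.

\subsection*{Products in Bohr sets}
Since $m^2-n^2=(m-n)(m+n)$, Theorem \ref{main} is a statement about products $hc$ for which $hc\al$ is close to an integer vector. We can count such products even when one factor is much shorter than the other.

\begin{theorem}\label{products}
Let $\al\in\R^d$ be of linear type $\omega$, and fix $\eta\in(0,1)$ and $A\ge1$. Suppose that $T\ge3$ and
\begin{equation}\label{range}
T^{\omega-d+\eta}\le H\le T^{1/\eta}.
\end{equation}
For $0\le\lambda\le A$ and a box $B\subset[-A,A]^d$, let
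\[
F(h):=\#\{(c,\bb)\in\Z\times\Z^d:\ 0<c\le\lambda T^d,\ T(hc\al-\bb)\in B\}.
\]
Then
\[
\frac1H\sum_{h\le H}F(h)=\lambda\vol(B)+O\left((\log T)^{-1/(11(d+1))}\right).
\]
\end{theorem}

For the algebraic vectors above, $H$ may be any fixed positive power of $T$. The difficulty is that $F(h)$ counts the points of a unimodular lattice in a region of bounded volume, so there is no asymptotic formula for an individual $h$. Section \ref{outline} describes the argument and reduces the theorem to two propositions, which are proved in Sections \ref{short} and \ref{remove}.

\subsection*{Notation}
We put $r=d+1$ and $e(x)=e^{2\pi ix}$. We write $|\bx|$ for the supremum norm and $\|\bx\|$ for the distance in this norm to the nearest integer vector. A box is a product of bounded intervals, which may be open, closed or half-open. For a lattice $\Gamma$, we let $n_\rho(\Gamma)$ be the number of its non-zero vectors of norm at most $\rho$. The divisor function is $\tau(n)$, and $P^+(n)$ is the largest prime factor of $n$. Implied constants may depend on $\al,\omega,\eta$ and $A$. In proving Theorem \ref{products} we may, and do, assume that $T$ is large.

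\section{Auxiliary results about lattices}

For $\bx\in\R^d$, define the unimodular lattice
\[
\Lambda(\bx,T):=\{(c/T^d,\ T(c\bx-\bb)):\ c\in\Z,\ \bb\in\Z^d\}\subset\R^r.
\]
Then $F(h)$ is the number of points of $\Lambda(h\al,T)$ in $(0,\lambda]\times B$. The dual lattice is
\begin{equation}\label{dual}
\Lambda(\bx,T)^*=\{(T^d(z+\ba\cdot\bx),\ -\ba/T):\ z\in\Z,\ \ba\in\Z^d\}.
\end{equation}
We collect three standard facts.

\begin{lemma}\label{geom}
Let $\Gamma\subset\R^r$ be a lattice, and let $R\ge1$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is unimodular and $n_{1/R}(\Gamma)=0$, then $\Gamma=g\Z^r$, where $g$ and $g^{-1}$ have entries $\ll R^{d^2}$.
\item[(b)] If $n_R(\Gamma^*)=0$, then $\Gamma$ has a basis of vectors of norm $\ll1/R$.
\item[(c)] If $\Gamma$ contains $r$ linearly independent vectors of norm at most $s\le2A$, then every box $\CR\subset[-2A,2A]^r$ contains $(\vol(\CR)+O(s))/\det\Gamma$ points of $\Gamma$.
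\end{enumerate}
\end{lemma}

\begin{proof}
The last successive minimum of $\Gamma$ is $\ll R^d$ in (a), by Minkowski's second theorem, and $\ll1/R$ in (b), by Mahler's transference theorem. Every lattice has a basis whose vectors are bounded by a constant times its last minimum; see \cite[Chapters V and VIII]{Cas} for these results. The bound for $g^{-1}$ follows from Cramer's rule. In (c), the parallelepiped spanned by the given vectors contains a fundamental domain for $\Gamma$ and lies in $[-rs,rs]^r$. We translate this domain by the points of $\Gamma\cap\CR$ and compare volumes.
\end{proof}

The next lemma lets us truncate lattice point counts. It is important that the exponent of $1/\delta$ is $d$ rather than $d+1$.

\begin{lemma}\label{trunc}
There is a constant $C_0=C_0(d,A)\ge1$ such that, if $0<\delta\le1$ and $\Gamma\subset\R^r$ is a lattice with $\det\Gamma\ge1$, then
\[
\#(\Gamma\cap[-2A,2A]^r)\le C_0\delta^{-d}\big(1+n_\delta(\Gamma)\big).
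\]
\end{lemma}

\begin{proof}
If the points being counted span $\R^r$, there are $O(1)$ of them by Lemma \ref{geom}(c). Otherwise they lie in a hyperplane, and so can be covered by $O(\delta^{-d})$ cubes of side $\delta$. Taking differences, we see that each cube contains at most $1+n_\delta(\Gamma)$ lattice points.
\end{proof}

\section{Outline of the proof of Theorem \ref{products} and proofs of Theorems \ref{main} and \ref{sharp}}\label{outline}

We begin with the two theorems on pair correlation.

\begin{proof}[Deduction of Theorem \ref{main} from Theorem \ref{products}]
We may assume that $N$ is large. The pairs with $m<n$ are counted like those with $m>n$, with $-B$ in place of $B$, so we consider $m>n$. Put $h=m-n$ and $c=m+n$. Then $(h,c)$ runs over the integer points with $h\equiv c\pmod2$ in the triangle $0<h<c\le2N-h$, which has area $N^2$.

Let $T=N^{1/d}$ and $Q=\lceil(\log N)^{1/(22r)}\rceil$, and fix $0<\eta<\min\{2d-\omega,1/d\}$. Let $s,t\in\{1,2\}$, $1/Q\le x\le1$ and $0\le y\le2$. The vector $st\al$ is also of linear type $\omega$, and we apply Theorem \ref{products} to it with $H=xN/s$ and $\lambda=y/t$. This shows that the number of $(h,c,\bb)$ with
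\[
0<h\le xN,\quad 0<c\le yN,\quad s\mid h,\quad t\mid c,\quad T(hc\al-\bb)\in B
\]
is $xyN\vol(B)/(st)+O(N/Q^2)$. Since
\[
{\bf1}_{h\equiv c\ (2)}=1-{\bf1}_{2\mid h}-{\bf1}_{2\mid c}+2\cdot{\bf1}_{2\mid h}{\bf1}_{2\mid c},
\]
the count with $h\equiv c\pmod 2$ in place of the divisibility conditions is $\frac12xyN\vol(B)+O(N/Q^2)$. Our triangle lies between two disjoint unions of at most $Q$ rectangles with sides $(i-1)N/Q<h\le iN/Q$, each union having area $N^2(1+O(1/Q))$. Hence the pairs with $m>n$ contribute $\frac12\vol(B)+O(1/Q)$ to $R_N(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Given $Q\in\mathbb N$, choose $\ba\ne0$ with $|\ba|^{2d}\|\ba\cdot\al\|\le(2Q)^{-2d}/(6Q)$, and set $T=2Q|\ba|$ and $N=T^d$. Then $\|n^2t\ba\cdot\al\|\le1/6$ for $n\le N$ and $t\le Q$. Consider the Fej\'er kernel
\[
G(\bx)=\sum_{\bv\in\Z^d,\ |\bv|<T}e(\bv\cdot\bx)\prod_{i=1}^d\left(1-\frac{|v_i|}T\right).
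\]
Keeping only the frequencies $\bv=t\ba$, we find that
\[
\sum_{m,n\le N}G((m^2-n^2)\al)\ge2^{-d}\sum_{t\le Q}\Big|\sum_{n\le N}e(n^2t\ba\cdot\al)\Big|^2\gg QN^2.
\]
Now divide the torus into $T^d$ cubes $I$ of side $1/T$, and let $N_I$ be the number of $n\le N$ with $n^2\al\in I$. We have $G(\bx)\ll T^d\prod_i(1+T\|x_i\|)^{-2}$ and $2N_IN_{I'}\le N_I^2+N_{I'}^2$. So the same sum is
\[
\ll T^d\sum_IN_I^2\le N^2\big(1+R_N([-1,1]^d)\big).
\]
Letting $Q\to\infty$ proves the theorem.
\end{proof}

We turn to Theorem \ref{products}. Its first ingredient is an upper bound that loses less than any power of $\log T$.

\begin{prop}\label{short prop}
Let $\al$ be of linear type $\omega$, and assume \eqref{range}. If $\epsilon>0$ and $(\log T)^{-3}\le\rho\le1$, then
\[
\sum_{h\le H}n_\rho(\Lambda(h\al,T))\ll_\epsilon\rho^rH(\log T)^\epsilon.
\]
\end{prop}

For the second ingredient, we set
\[
Z=\log T,\qquad\theta=Z^{-1/10},\qquad\delta=\theta^{1/r},\qquad Y=C_0\delta^{-d},
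\]
so that $Y\theta=C_0\delta$. We shall factor $h=\ell pj$, where $p$ and $\ell$ are primes lying respectively in
\[
I_1=\big(\exp(Z^{1/10}),\exp(Z^{1/5})\big]\qquad\text{and}\qquad I_2=\big(\exp(Z^{3/10}),\exp(Z^{2/5})\big].
\]
We call an interval $(x,x']$ \emph{narrow} if $1+\theta/3\le x'/x\le1+\theta$.

\begin{prop}\label{key prop}
Let $\al,H,T$ and $B$ be as in Theorem \ref{products}, and let $0\le\lambda\le2A$. Let $\CP$ and $\CL$ be the sets of primes in narrow intervals $(P,P']\subset I_1$ and $(L,L']\subset I_2$. Put $J=H/(LP)$ and
\[
F_\lambda(\ell,p,j):=\#\{(c,\bb):\ \ell p\mid c,\ \ 0<c\le\lambda LPT^d,\ \ T(cj\al-\bb)\in B\}.
\]
Then
\[
\sum_{j\le J}\sum_{p\in\CP}\bigg|\frac1{|\CL|}\sum_{\ell\in\CL}\min\{F_\lambda(\ell,p,j),Y\}-\lambda\vol(B)\bigg|\ll\delta J|\CP|.
\]
\end{prop}

\begin{proof}[Deduction of Theorem \ref{products} from Propositions \ref{short prop} and \ref{key prop}]
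Lemma \ref{trunc} and Proposition \ref{short prop} give
\begin{equation}\label{tail}
0\le\sum_{h\le H}\big(F(h)-\min\{F(h),Y\}\big)\le Y\sum_{h\le H}n_\delta(\Lambda(h\al,T))\ll_\epsilon\delta HZ^\epsilon.
\end{equation}
It remains to sum $D(h):=\min\{F(h),Y\}-\lambda\vol(B)$, which is $O(Y)$.

We use Ramar\'e's weights, as in \cite{MR}. Let $\nu_i(n)$ be the number of primes in $I_i$ that divide $n$, and let $w(j)=(1+\nu_1(j))^{-1}(1+\nu_2(j))^{-1}$. The sum of $w(j)$ over the factorizations $h=\ell pj$ with primes $p\in I_1$ and $\ell\in I_2$ lies in $[0,1]$. It equals $1$ unless $\nu_1(h)\nu_2(h)=0$ or $h$ is divisible by the square of a prime in $I_1\cup I_2$. By the upper bound sieve there are $O(\theta H)$ such $h\le H$, whence
\[
\sum_{h\le H}D(h)=\sum_{p\in I_1}\sum_{\ell\in I_2}\sum_{j\le H/(\ell p)}w(j)D(\ell pj)+O(\delta H).
\]
Partition $I_1$ and $I_2$ into narrow intervals, and consider the terms with $p\in\CP$ and $\ell\in\CL$. Extending the inner sum to $j\le J$ changes their total by $O(Y\theta J|\CP||\CL|)$. Moreover,
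\[
F_\lambda(\ell,p,j)\le F(\ell pj)\le F_{\lambda(1+\theta)^2}(\ell,p,j).
\]
Two applications of Proposition \ref{key prop} show that these terms contribute
\[
\ll\delta J|\CP||\CL|\ll\delta H\sum_{p\in\CP}\sum_{\ell\in\CL}\frac1{\ell p}.
\]
Therefore $\sum_{h\le H}D(h)\ll\delta H(\log Z)^2$. Since $\delta=Z^{-1/(10r)}$, this and \eqref{tail} prove the theorem.
\end{proof}

Here is the idea behind Proposition \ref{key prop}. In suitable coordinates, $F_\lambda(\ell,p,j)$ counts small vectors $\bv\in\Z^r$ with $\ell p\mid\bk_j\cdot\bv$, where $\bk_j$ is a large integer vector about which we know very little. We replace $\bk_j\bmod p$ by a free variable $\bu\in\mathbb P^d(\mathbb F_p)$, and call $\bu$ exceptional if the average of the count over $\ell$ is far from $\lambda\vol(B)$. We must show that $\bk_j\bmod p$ is rarely exceptional.

A determinant argument, as in Gallagher's larger sieve \cite{Gal}, shows that any large family of the $\bk_j$ is spread over at least $p/Z^{O(1)}$ points of $\mathbb P^d(\mathbb F_p)$, for most $p$. (A determinant estimate is also used in \cite{PC}, and we claim no novelty for this step.) For $d=1$ this is a substantial part of the projective line. For $d\ge2$ it is a tiny part of the space, so it is not enough to know that a small proportion of the $\bu$ are exceptional. Instead we take $\ell$ much larger than $p$, and use the large sieve to prove that only $Z^{O(1)}$ points per prime are exceptional, on average.

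These points depend on $j$. However, the average over $\ell$ can be computed approximately from a small sample of primes $\ell$, simultaneously for all $p$ and $\bu$. So the $j$ fall into only $T^{o(1)}$ classes, each with a common exceptional set, and the larger sieve applies within each class. The sampling step is Maurey's empirical method \cite{Pis}. The overall scheme resembles the list decoding of tensor product codes in \cite{GGR}.

\section{Short vectors and Hooley's function: proof of Proposition \ref{short prop}}\label{short}

Let $\Delta(n)=\max_{x>0}\#\{h\mid n:\ x<h\le ex\}$. We use Tenenbaum's estimate \cite{Ten}
\begin{equation}\label{hooley}
\sum_{n\le x}\Delta(n)\ll_\epsilon x(\log x)^\epsilon\qquad(x\ge2),
\end{equation}
and the following bound for smooth numbers, which is \cite[Lemma 3.2]{BGGK}:
\begin{equation}\label{smooth}
\sum_{n>y^u,\ P^+(n)\le y}\frac1n\ll\frac{\log y}{u^u}+e^{-\sqrt{\log y}}\qquad(y\ge2,\ u\ge1).
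\end{equation}
We transfer \eqref{hooley} to a Bohr set by a familiar sieve argument; compare \cite{NT}, and \cite{HB,Tru} for related bounds when $d=1$.

Put $M=\rho HT^d$, $E=2^d\rho^rH$ and $\CB=\{1\le m\le M:\|m\al\|\le\rho/T\}$. A non-zero vector of $\Lambda(h\al,T)$ of norm at most $\rho$ has $c\ne0$, and is determined by $c$. Writing $m=h|c|$, we see that the sum in the proposition equals
\[
2\sum_{m\in\CB}t(m),\qquad\text{where}\quad t(m)=\#\{h\mid m:\ Hm/M\le h\le H\}.
\]

\begin{lemma}\label{level}
Let $\kappa=\eta/(\omega+2)$ and $U=T^{\kappa/5}$. For $q\le U^2$ and $0<x\le1$, we have
\[
\#\{m\in\CB:\ m\le xM,\ q\mid m\}=xE/q+O(HT^{-\kappa}).
\]
\end{lemma}

\begin{proof}
The lattice $\Gamma$ of points $(m/(HT^d),T(m\al-\bb))$ has determinant $1/H$. Its dual consists of the points $(HT^d(z+\ba\cdot\al),-\ba/T)$. If such a point is non-zero and has norm at most $T^\kappa$, then $0<|\ba|\le T^{1+\kappa}$. Then \eqref{dioph} and \eqref{range} give
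\[
T^\kappa\gg HT^{d-\omega(1+\kappa)}\ge T^{\eta-\omega\kappa}=T^{2\kappa},
\]
which is false for large $T$. By Lemma \ref{geom}(b), $\Gamma$ has a basis of vectors of norm $\ll T^{-\kappa}$. The sublattice on which $q\mid m$ has index $q$ and contains $q\Gamma$. We apply Lemma \ref{geom}(c) to it, with $s\ll qT^{-\kappa}$ and $\CR=(0,x\rho]\times[-\rho,\rho]^d$.
\end{proof}

In particular, $\CB$ contains $O(E/q)$ multiples of each $q\le U^2$. Following Landreau \cite{Lan}, write $m\le M$ as a product of as few factors as possible, each being prime or at most $U$. At most one factor is $\le\sqrt U$, so there are $O(1)$ factors. Hence $\tau(m)\le(2\tau(q))^{O(1)}$ for some divisor $q\le U$ of $m$. It follows that, for some constant $C_1$,
\begin{equation}\label{tau2}
\sum_{m\in\CB}\tau(m)^2\ll E\sum_{q\le U}\frac{\tau(q)^{O(1)}}q\ll EZ^{C_1}.
\end{equation}

Let $y=T^{1/(\epsilon\log Z)}$; we may assume that $y\le\sqrt U$. Write $m=m_1m_2$, where $m_1$ is the largest divisor of $m$ with no prime factor exceeding $y$. If $m_1>U$, then $m$ has a divisor $q\in(U,Uy]$ with $P^+(q)\le y$. We apply \eqref{smooth} with $u=\kappa\epsilon(\log Z)/5$, for which $u^u$ exceeds any fixed power of $Z$. Together with Lemma \ref{level}, it shows that
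\[
\#\{m\in\CB:\ m_1>U\ \text{ or }\ m\le MZ^{-C_1}\}\ll_\epsilon EZ^{-C_1}.
\]
Since $t(m)\le\tau(m)$, these $m$ contribute $O_\epsilon(E)$ to $\sum t(m)$, by \eqref{tau2} and the Cauchy--Schwarz inequality.

The integer $m_2$ has $O(\epsilon\log Z)$ prime factors, counted with multiplicity. So the remaining $m$ satisfy
\[
t(m)\le\big(1+\log(M/m)\big)\Delta(m_1)\tau(m_2)\ll_\epsilon Z^{O(\epsilon)}\Delta(m_1).
\]
For a given $m_1\le U$, Lemma \ref{level} and Selberg's sieve of level $U$ bound the number of such $m\in\CB$ by
\[
\ll\frac E{m_1\log y}+U^2HT^{-\kappa}\ll\frac E{m_1\log y}.
\]
By \eqref{hooley} and partial summation, their total contribution is
\[
\ll_\epsilon\frac{EZ^{O(\epsilon)}}{\log y}\sum_{m_1\le U}\frac{\Delta(m_1)}{m_1}\ll_\epsilon EZ^{O(\epsilon)}.
\]
As $\epsilon$ is arbitrary, Proposition \ref{short prop} follows. \qed

\section{Removing a prime from the modulus: proof of Proposition \ref{key prop}}\label{remove}

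For every fixed $C$ we have $Z^C\le P$ and $P^C\le L=T^{o(1)}$. Since $\theta\ge1/\log P$, the Prime Number Theorem with the classical error term gives $|\CP|\ge P/Z$ and $|\CL|\ge L/Z$. Put
\[
V=(LP)^{1/r},\qquad T_1=TV,\qquad T_2=TP^{1/r},\qquad\Lambda_j=\Lambda(j\al,T_1).
\]
Call a unimodular lattice \emph{balanced} if it has no non-zero vector of norm at most $Z^{-2}$. Let $\CL_j$ be the set of $\ell\in\CL$ for which $\Lambda(\ell j\al,T_2)$ is balanced. Call $j\le J$ \emph{regular} if $\Lambda_j$ is balanced and $|\CL_j|\ge(1-\theta)|\CL|$.

\begin{lemma}\label{regular}
All but $O(\theta J)$ of the integers $j\le J$ are regular.
\end{lemma}

\begin{proof}
The pairs $(J,T_1)$ and $(2LJ,T_2)$ satisfy \eqref{range} with $\eta/2$ in place of $\eta$. We apply Proposition \ref{short prop} to them with $\rho=Z^{-2}$ and $\epsilon=1$. It shows that $\Lambda_j$ is unbalanced for $O(JZ^{-3})$ integers $j\le J$, and that $\Lambda(h\al,T_2)$ is unbalanced for $O(LJZ^{-3})$ integers $h\le2LJ$. Each such $h$ has $O(Z)$ prime factors, so $\sum_{j\le J}|\CL\setminus\CL_j|\ll J|\CL|/Z$. Hence $|\CL\setminus\CL_j|>\theta|\CL|$ for $\ll J/(\theta Z)\le\theta J$ values of $j$.
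\end{proof}

For each regular $j$, use Lemma \ref{geom}(a) to write $\Lambda_j=g_j\Z^r$, where $g_j^{\pm1}$ have entries of size at most $Z^{O(1)}$. Let $\bk_j$ be $T_1^d$ times the first row of $g_j$. Then the integer $c$ belonging to the lattice point $g_j\bv$ is $\bk_j\cdot\bv$. Since $c$ takes every integer value, $\bk_j$ is a primitive integer vector. Also $|\bk_j|\le T^r$.

We work with the two boxes $\CK=(0,\lambda]\times B$ and $\CK'=[-\delta,\delta]^r$. For $\CR\in\{\CK,\CK'\}$, let
\[
\CV_j(\CR)=\{\bv\in\Z^r\setminus\{0\}:\ g_j\bv\in V\CR\}.
\]
All these sets lie in one cube $[-X,X]^r$, with $V\le X\le VZ^{O(1)}$. Let $\CU$ be the set of pairs $(p,\bu)$ with $p\in\CP$ and $\bu\in\mathbb P^d(\mathbb F_p)$. For $(p,\bu)\in\CU$, define
\begin{align*}
S_j(\CR;\ell,p,\bu)&=\#\{\bv\in\CV_j(\CR):\ \ell\mid\bk_j\cdot\bv,\ \ p\mid\bu\cdot\bv\},\\
\Phi_j(p,\bu)&=\frac1{|\CL|}\sum_{\ell\in\CL}\min\{S_j(\CK;\ell,p,\bu),Y\}.
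\end{align*}
Being primitive, $\bk_j$ defines a point of $\mathbb P^d(\mathbb F_p)$ for every $p$, and we have
\begin{equation}\label{identify}
F_\lambda(\ell,p,j)=S_j(\CK;\ell,p,\bk_j).
\end{equation}
So we have to show that $\Phi_j(p,\bk_j)$ is usually close to $\vol(\CK)$. We first show that $\Phi_j$ has very few exceptional values.

\begin{lemma}\label{list}
For each regular $j$ there is a set $\CE_j\subset\CU$ with $|\CE_j|\le PZ^{O(1)}$ such that
\[
\Phi_j(p,\bu)=\vol(\CK)+O(\delta)\qquad\text{for all }(p,\bu)\in\CU\setminus\CE_j.
\]
\end{lemma}

\begin{proof}
Let $\CR\in\{\CK,\CK'\}$. Define $f(\bv)=|\CL|^{-1}\#\{\ell\in\CL_j:\ell\mid\bk_j\cdot\bv\}$ for $\bv\in\CV_j(\CR)$, and $f(\bv)=0$ otherwise. For $\ell\in\CL_j$ we have
\[
\{V^{-1}g_j\bv:\ \bv\in\Z^r,\ \ell\mid\bk_j\cdot\bv\}=P^{-1/r}\,\mathrm{diag}(\ell/L,1,\dots,1)\,\Lambda(\ell j\al,T_2).
\]
This lattice has determinant $\ell/(LP)$. By Lemma \ref{geom}(a), it has a basis of vectors of norm at most $P^{-1/r}Z^{O(1)}\le\theta$. By Lemma \ref{geom}(c), it therefore has $P(\vol(\CR)+O(\theta))$ non-zero points in $\CR$. Averaging over $\ell$, we obtain
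\begin{equation}\label{mass}
\frac1p\sum_\bv f(\bv)=\vol(\CR)+O(\theta)\qquad(p\in\CP).
\end{equation}

A non-zero point of $\Lambda_j$ with $c=0$ has norm at least $T_1>2AV$. Thus $0<|\bk_j\cdot\bv|\le T^{O(1)}$ for $\bv\in\CV_j(\CR)$, and $\bk_j\cdot\bv$ has $O(Z)$ prime factors. Hence $f(\bv)\ll Z^2/L$, and \eqref{mass} gives
\[
\sum_\bv f(\bv)^2\ll Z^2P/L.
\]

Let $\widehat f(\bx)=\sum_\bv f(\bv)e(\bx\cdot\bv)$. The $r$-dimensional large sieve \cite{Hux} states that, for $f$ supported in $[-X,X]^r$, the sum of $|\widehat f|^2$ over any $\beta$-separated subset of $\R^r/\Z^r$ is $\ll(X+1/\beta)^r\sum_\bv|f(\bv)|^2$. The points $\ba/p$ with $p\in\CP$ and $\ba\in\mathbb F_p^r\setminus\{0\}$ are $(2P)^{-2}$-separated, and $X\ge P^2$. Therefore
\begin{equation}\label{large sieve}
\sum_{p\in\CP}\ \sum_{\ba\in\mathbb F_p^r\setminus\{0\}}|\widehat f(\ba/p)|^2\ll X^r\cdot\frac{Z^2P}L\le P^2Z^{O(1)}.
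\end{equation}
By orthogonality and the Cauchy--Schwarz inequality,
\[
\bigg|\sum_{\bv:\ p\mid\bu\cdot\bv}f(\bv)-\frac1p\sum_\bv f(\bv)\bigg|^2=\bigg|\frac1p\sum_{t=1}^{p-1}\widehat f(t\bu/p)\bigg|^2\le\frac1p\sum_{t=1}^{p-1}|\widehat f(t\bu/p)|^2.
\]
As $\bu$ runs over representatives for $\mathbb P^d(\mathbb F_p)$, the vectors $t\bu$ cover $\mathbb F_p^r\setminus\{0\}$ exactly once. So by \eqref{large sieve}, the sum of the left side over $\CU$ is at most $PZ^{O(1)}$. Let $\CE_j$ consist of the pairs $(p,\bu)$ at which the left side exceeds $\theta^2$ for at least one of the two boxes $\CR$. Then $|\CE_j|\le PZ^{O(1)}$. Outside $\CE_j$, relation \eqref{mass} yields
\begin{equation}\label{untruncated}
\frac1{|\CL|}\sum_{\ell\in\CL_j}S_j(\CR;\ell,p,\bu)=\vol(\CR)+O(\theta)\qquad(\CR=\CK,\CK').
\end{equation}

It remains to insert the truncation. The points $V^{-1}g_j\bv$ with $\ell\mid\bk_j\cdot\bv$ and $p\mid\bu\cdot\bv$ form a lattice of determinant $\ell p/(LP)\ge1$. So Lemma \ref{trunc} gives
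\[
0\le S_j(\CK;\ell,p,\bu)-\min\{S_j(\CK;\ell,p,\bu),Y\}\le YS_j(\CK';\ell,p,\bu).
\]
We sum this over $\ell\in\CL_j$ and use \eqref{untruncated}, noting that $\vol(\CK')=2^r\theta$. The primes $\ell\notin\CL_j$ contribute at most $Y\theta$ to $\Phi_j$. Thus $\Phi_j(p,\bu)=\vol(\CK)+O(Y\theta)$ outside $\CE_j$, and $Y\theta\ll\delta$.
\end{proof}

Next we show that, up to a small error, there are few possibilities for the function $\Phi_j$.

\begin{lemma}\label{sample}
The regular $j$ can be partitioned into at most $\exp(O(Z^{9/10}))$ classes in such a way that $|\Phi_j-\Phi_{j'}|\le2\delta$ throughout $\CU$ whenever $j$ and $j'$ belong to the same class.
\end{lemma}

\begin{proof}
Fix a regular $j$, let $K=\lceil Z^{1/2}\rceil$, and choose $\ell_1,\dots,\ell_K$ independently and uniformly from $\CL$. By Hoeffding's inequality, for a given $(p,\bu)$ the bound
\begin{equation}\label{approx}
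\bigg|\Phi_j(p,\bu)-\frac1K\sum_{i=1}^K\min\{S_j(\CK;\ell_i,p,\bu),Y\}\bigg|\le\delta
\end{equation}
fails with probability at most $2\exp(-2K\delta^2/Y^2)\le2\exp(-2Z^{3/10}/C_0^2)$. On the other hand, $|\CU|\le P^{O(1)}\le\exp(O(Z^{1/5}))$. So there is a choice of $\ell_1,\dots,\ell_K$ for which \eqref{approx} holds on all of $\CU$. We fix one such choice for each $j$.

As a function of $(p,\bu)$, the sum in \eqref{approx} is determined by the data
\[
\CV_j(\CK),\qquad(\ell_1,\dots,\ell_K),\qquad(\bk_j\bmod\ell_1,\ \dots,\ \bk_j\bmod\ell_K).
\]
We classify the $j$ according to these data. The set $\CV_j(\CK)$ is cut out of $\Z^r\cap[-X,X]^r$ by $2r$ open or closed half-spaces. Half-spaces cut out at most $(n+1)^{r+1}$ subsets of any set of $n$ points in $\R^r$, by the Sauer--Shelah lemma. So there are $X^{O(1)}$ possibilities for $\CV_j(\CK)$. There are at most $(2L)^{(r+1)K}$ possibilities for the other data. Since $\log L\le Z^{2/5}$, the lemma follows.
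\end{proof}

Finally, we need to know that the vectors $\bk_j$ rarely coincide.

\begin{lemma}\label{distinct}
There is a constant $\sigma>0$ such that, for each regular $j$, at most $JT^{-\sigma}$ regular $j'$ satisfy $\bk_{j'}=\pm\bk_j$.
\end{lemma}

\begin{proof}
Write $\bk_j=(c_1,\dots,c_r)$, and suppose that $\bk_{j'}=\pm\bk_j$. The bound on the second row of $g_{j'}$ shows that $\|c_ij'\alpha_1\|\le Z^{O(1)}/T_1$ for all $i$. Now $c_ij'\alpha_1$ is the inner product of the vector $(T_1^dj'\alpha_1,0,\dots,0)$ with the $i$th column of $g_j$. Since $g_j^{-1}$ has entries of size at most $Z^{O(1)}$, this vector lies within $Z^{O(1)}/T_1$ of a point of $\Lambda_j^*$. By \eqref{dual}, there is $\ba\in\Z^d$ with
\[
|\ba|\le Z^{O(1)}\qquad\text{and}\qquad\|j'\alpha_1-j\,\ba\cdot\al\|\le Z^{O(1)}T_1^{-r}\le1/T.
\]
If two distinct integers $j',j''$ give the same $\ba$, then $\|(j'-j'')\alpha_1\|\le2/T$, and so $|j'-j''|\gg T^{1/\omega}$ by \eqref{dioph}. The number of $j'$ is therefore at most $Z^{O(1)}(1+JT^{-1/\omega})$. This suffices, because $J\ge T^{\eta/2}$.
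\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{key prop}]
By \eqref{identify}, the summand in the proposition equals $|\Phi_j(p,\bk_j)-\vol(\CK)|$ when $j$ is regular. Every summand is $O(Y)$, and $Y\theta\ll\delta$, so we may discard $O(\theta J|\CP|)$ pairs $(j,p)$. We discard the irregular $j$, using Lemma \ref{regular}. We also discard the classes of Lemma \ref{sample} that have fewer than $JT^{-\sigma/2}$ elements. Together these contain at most $JT^{-\sigma/2+o(1)}\le\theta J$ integers.

Let $\CC$ be one of the remaining classes, and choose $j_0\in\CC$. Lemmas \ref{list} and \ref{sample} show that
\begin{equation}\label{good}
\Phi_j(p,\bk_j)=\vol(\CK)+O(\delta)\qquad\text{if }j\in\CC\text{ and }(p,\bk_j)\notin\CE_{j_0}.
\end{equation}
Let $W(p,\bu)$ be the number of $j\in\CC$ for which $\bk_j$ reduces to $\bu$ in $\mathbb P^d(\mathbb F_p)$. If $\bk_j$ and $\bk_{j'}$ have the same reduction, then $p$ divides every $2\times2$ minor of the matrix with these two rows. If $\bk_{j'}\ne\pm\bk_j$, then some minor is non-zero, since both vectors are primitive. Its absolute value is at most $2T^{2r}$, so there are $O(Z)$ such primes $p$. Treating the pairs with $\bk_{j'}=\pm\bk_j$ by Lemma \ref{distinct}, we obtain
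\[
\sum_{(p,\bu)\in\CU}W(p,\bu)^2\ll Z|\CC|^2+|\CP||\CC|JT^{-\sigma}\ll Z|\CC|^2,
\]
because $|\CC|\ge JT^{-\sigma/2}$ and $|\CP|=T^{o(1)}$. By the Cauchy--Schwarz inequality, the number of pairs $(j,p)\in\CC\times\CP$ not covered by \eqref{good} is
\[
\sum_{(p,\bu)\in\CE_{j_0}}W(p,\bu)\ll|\CE_{j_0}|^{1/2}Z^{1/2}|\CC|\le P^{1/2}Z^{O(1)}|\CC|\le\theta|\CC||\CP|.
\]
Summed over all classes, these pairs number $O(\theta J|\CP|)$, and we discard them too. Each remaining summand is $O(\delta)$ by \eqref{good}. This proves Proposition \ref{key prop}, and with it Theorems \ref{products} and \ref{main}.
\end{proof}

\end{document}
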